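\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathcal G}
\newcommand{\mm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\title[Bernstein--Sato roots and Tjurina numbers]
{Bernstein--Sato roots and Tjurina numbers of general isolated singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

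\begin{document}
\begin{abstract}
We estimate the Bernstein--Sato polynomial and the Tjurina number of a
general member $f$ of any $\mu$-constant stratum, in any number $N$ of
variables. Every root of $b_f$ lies in $(-1-\delta,0)$, and $\tau/\mu$
is within $\delta$ of its infimum over all singularities in $N$
variables. Here $\delta$ depends only on $N$ and on the ratios of log
discrepancy to vanishing order along the Rees valuations of the Jacobian
ideal. For semiquasihomogeneous germs whose principal part has
multiplicity $m$, and for general elements of the $m$-th power of an
ideal of finite colength, one can take $\delta=C(N)\,m^{-1/N}$,
independently of the weights and of the ideal. For the roots this order
is optimal. As a result, the monodromy determines all but $O(\delta\mu)$
of the generic $b$-exponents, and $1/f$ generates $\OO[1/f]$ as a
$\mathcal D$-module once $\delta<1$.
\end{abstract}
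\maketitle
\tableofcontents

\section{Introduction and the main theorems}

\subsection{The invariants and the general germ}

The Tjurina number and the Bernstein--Sato polynomial both vary in
$\mu$-constant families. The problem of finding their generic values goes
back to Zariski and to Yano, and it has been solved for plane branches.
This paper proves estimates for both generic values in every dimension.
They are uniform over all strata, and they become asymptotically exact
when one numerical invariant of the Jacobian ideal is small.

Fix $N\geq2$, and let $\OO=\C\{x_1,\ldots,x_N\}$ have maximal ideal
$\mm$. Throughout, $f\in\mm^2$ has an isolated critical point,
$J=J(f)$ is its Jacobian ideal, and
\[
 \mu(f)=\dim_\C\OO/J,\qquad \tau(f)=\dim_\C\OO/(f,J).
\]
A bar over an ideal denotes integral closure.

Let $H=\Omega^N/df\wedge d\Omega^{N-2}$ be the Brieskorn lattice and
$\widetilde H=\sum_{i\geq0}(\partial_tt)^iH$ its saturation. The $\mu$
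eigenvalues of $\partial_tt$ on $\widetilde H/t\widetilde H$ are the
\emph{$b$-exponents} of $f$. By Malgrange's theorem \cite{Mal75},
$b_f(s)/(s+1)$ is the minimal polynomial of $-\partial_tt$ on this
space. The $b$-exponents lie in $(0,N)$, and we write $\alpha^+(f)$ for
the largest one. The Tjurina number measures the first step of the
saturation:
\[
 \mu-\tau=\dim_\C(H+\partial_ttH)/H.
\]

A germ with Milnor number $\mu$ is right equivalent to its $(\mu+1)$-jet.
These jets form a locally closed set $\Sigma_\mu$, the $\mu$-constant
stratum.

\begin{definition}\label{def:general}
The germ $f$ is \emph{general} if the Tjurina number and the
Bernstein--Sato polynomial are constant near its jet in $\Sigma_\mu$.
General members of an affine subspace of $\OO$ are defined in the same
way, using jets of sufficiently high order.
\end{definition}

Both invariants are generically constant in irreducible families; for
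$b_f$, see \cite{Bahloul}. Hence the general germs are open and dense in
every component of $\Sigma_\mu$.

\subsection{The estimates}

\begin{notation}
For an $\mm$-primary ideal $\fb$, put
\[
 \eps(\fb)=\max_E\frac{A_E}{\ord_E\fb}.
\]
Here $E$ runs over the exceptional prime divisors of the normalized
blow-up of $\fb$, and $A_E$ is the log discrepancy of $E$ over $\C^N$.
Put $\eps(f)=\eps(J(f))$. Finally, let
\[
 c_N=\operatorname{vol}\bigl\{u\in[0,1]^N:
       |u_1+\cdots+u_N-N/2|\leq1/2\bigr\}.
\]
\end{notation}

An ordinary point of multiplicity $m$ has $\eps(f)=N/(m-1)$. The first
values of $c_N$ are $c_2=3/4$ and $c_3=2/3$. Ma and Zuo
\cite[Theorem~4.5]{MaZuo} prove that every isolated singularity satisfies
\begin{equation}\label{eq:MZ}
 \tau\geq c_N\,\mu.
\end{equation}

\begin{thmintro}\label{thm:main}
There is a constant $C$, depending only on $N$, such that every general
germ $f$ satisfies
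\begin{equation}\label{eq:main}
 \alpha^+(f)<1+\delta
 \qquad\text{and}\qquad
 c_N\leq\frac{\tau(f)}{\mu(f)}\leq c_N+\delta,
\end{equation}
where $\delta=C\,\eps(f)^{1/(2N)}$.
\end{thmintro}

For the standard families, $\delta$ can be read from the defining data.

\begin{thmintro}\label{thm:families}
With $C$ depending only on $N$, the inequalities \eqref{eq:main} hold for
a general member $f$ of each of the following families.
\begin{enumerate}
\item The germs $f_0+(\text{terms of higher weight})$, where $f_0$ is any
weighted homogeneous polynomial of multiplicity $m$ with an isolated
critical point. Here $\delta=C\,m^{-1/N}$.
\item The ideal $\fa^m$, where $\fa$ is any $\mm$-primary ideal and
$m\geq2$. Here $\delta=C\,m^{-1/N}$.
\item Any integrally closed $\mm$-primary ideal $\fb\subseteq\mm^2$.
Here $\delta=C\,\eps(\fb)^{1/(2N)}$.
\end{enumerate}
In {\rm(1)} and {\rm(2)}, the order $m^{-1/N}$ in the bound for
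$\alpha^+$ cannot be improved.
\end{thmintro}

Part (3) includes the general germ with a given convenient Newton
polyhedron. The bound for $\alpha^+$ has the following consequences.

\begin{thmintro}\label{thm:roots}
Let $f$ and $\delta$ be as in Theorem~\ref{thm:main} or
Theorem~\ref{thm:families}, and suppose that $\delta<1$.
\begin{enumerate}
\item Let $\delta\leq\alpha\leq1$. The multiplicity of $\alpha$ as a
$b$-exponent is the multiplicity of the monodromy eigenvalue
$e^{-2\pi i\alpha}$. The multiplicity of $-\alpha$ as a root of
$b_f(s)/(s+1)$ is the size of the largest Jordan block for this
eigenvalue.
\item For $0\leq x\leq1$, the number of $b$-exponents in $(0,x]$ is
$(x+O(\delta))\mu$. The implied constant depends only on $N$.
\item The only integer root of $b_f$ is $-1$, and
$\mathcal D\cdot f^{-1}=\OO[1/f]$.
\end{enumerate}
\end{thmintro}

Thus the generic $b$-exponents become uniformly distributed on $[0,1]$
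as $\delta\to0$, whereas those of a homogeneous polynomial of large
degree spread over all of $(0,N)$.

These results are asymptotic. The constant $C$ is large, and we do not
determine how the remaining exponents are divided between $(0,\delta)$
and $(1,1+\delta)$. We do not know whether the exponent $1/(2N)$ in
Theorem~\ref{thm:main} can be raised to $1/N$.

\subsection{Relation to earlier work}

Brian\c con, Granger and Maisonobe \cite{BGM} compute the generic Tjurina
number of deformations of $x^a+y^b$. Formulas for all plane branches are
given in \cite{AABM,GH}. In higher dimension, Wahl \cite{Wahl} and
Ma--Zuo \cite{MaZuo} treat deformations of Fermat polynomials, which show
that \eqref{eq:MZ} is sharp; see Almir\'on \cite{Almiron} for the origin
of that inequality.

Our starting point is the paper of Hu, Yau, Yu and Zuo \cite{HYYZ}. It
finds the minima of all higher Tjurina numbers at fixed multiplicity and
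shows that general ordinary points attain them. We use its order-zero
case in Section~\ref{sec:tjurina}. The second half of \eqref{eq:main}
shows that the limiting ratio $c_N$ is not special to ordinary points: it
is approached in every stratum with small $\eps$.

Yano \cite{Yano} conjectured a formula for the generic $b$-exponents of a
plane branch. Cassou-Nogu\`es \cite{CN} studied the case of one Puiseux
pair, and Blanco \cite{Blanco} proved the conjecture. In that formula a
rupture divisor $E$ contributes exponents below $1+A_E/\ord_Ef$.
Theorem~\ref{thm:main} is a bound of the same shape in all dimensions.

Brian\c con, Granger, Maisonobe and Miniconi \cite{BGMM} give an algorithm
for $b_f$ in the non-degenerate case and apply it to generic
semiquasihomogeneous germs. M.~Saito \cite{SaitoSemi} analyzes the shifts
of roots for deformations of Brieskorn--Pham polynomials, mainly when the
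spectral numbers are simple. Hertling and Stahlke \cite{HS} compare $b_f$
with $\tau$. The theorems above need no hypothesis on the Newton
polyhedron or on the monodromy.

The module $\mathcal D\cdot f^{-1}$ is studied in \cite{BS,MO,SaitoLen}.
For homogeneous $f$ of degree $m\geq N\geq3$, it is a proper submodule of
$\OO[1/f]$. In positive characteristic, $1/f$ always generates the
localization \cite{ABL}. Theorem~\ref{thm:roots}(3) gives the same
conclusion over $\C$ for general germs with small $\eps$.

\subsection{Structure and proof strategy}

We approximate $|\nabla f|$ by a weighted norm of a system of parameters
$y_1,\ldots,y_N$. The monomials in $y$ then replace the grading that is
available for a homogeneous germ.

Section~\ref{sec:filtration} shows that the filtration by these monomials
is close to the $V$-filtration, with an error that involves only $N$ and
the quality of the approximation. One inclusion is an estimate for
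periods. The other follows from it by residue duality and a bound for
colon ideals.

Section~\ref{sec:perturbation} adds to $f$ a sparse sum of monomials in
$y$. Their degrees are spaced more widely than the error, so that
individual products can be isolated in the expansion of a period. This
produces every class of order at least $\delta$ in the saturated lattice.
A second perturbation bounds the Tjurina number.
Section~\ref{sec:proofs} constructs the parameters $y$ and completes the
proofs. Section~\ref{sec:examples} proves sharpness.

\section{Scales and the $V$-filtration}\label{sec:filtration}

\subsection{Scales}

Let $y_1,\ldots,y_N$ be a system of parameters of $\OO$, with positive
rational weights $w_1,\ldots,w_N$. Put
$\|y\|=\max_i|y_i|^{1/w_i}$. For real $c$, let $I_c$ be the ideal
generated by the monomials in $y$ of weight at least $c$. Thus $I_c=\OO$
for $c\leq0$, and every $h\in I_c$ is $O(\|y\|^c)$ near the origin.

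\begin{definition}\label{def:scale}
Let $w$ be a positive rational number. These data form a
\emph{scale of mesh $w$} for $f$ if $w_i\leq w$ for all $i$, and
\[
 J(f)\subseteq I_{1-w},\qquad
 \|y\|=O(|\nabla f|)\quad\text{near the origin}.
\]
\end{definition}

Throughout Sections~\ref{sec:filtration} and~\ref{sec:perturbation}, we
fix $f$ and a scale of mesh $w$.

\begin{lemma}\label{lem:mu}
If $g\in I_{1+2w}$, then $\mu(f+g)=\mu(f)$.
\end{lemma}
\begin{proof}
The partial derivatives of $g$ lie in $I_{1+w}$, so
$|\nabla g|=o(|\nabla f|)$. Hence $J(f+g)$ and $J(f)$ are parameter ideals
with the same integral closure. They have the same multiplicity, and
therefore the same colength.
\end{proof}

\begin{notation}
The \emph{degree} of a monomial in $y$ will mean its weight divided by
$1+w$. Put $W_c=I_{(1+w)c}$, the ideal generated by the monomials of
degree at least $c$. Then
\begin{equation}\label{eq:W}
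 \deg y_i\leq w,\qquad J\subseteq W_{1-2w},\qquad
 W_{1+w}\subseteq I_{1+2w}=W_{1+w/(1+w)}.
\end{equation}
\end{notation}

\subsection{The Gauss--Manin system}

On $H$, the operator $t$ is multiplication by $f$, and
$z=\partial_t^{-1}$ is given by $z[d\eta]=[df\wedge\eta]$. They satisfy
$tz-zt=z^2$. Completing $H$ $z$-adically and inverting $z$ gives a
$\mu$-dimensional $\C(\!(z)\!)$-vector space $\GG_f\supseteq H$.

We use four standard facts; see \cite{Mal74,Var,SaitoBL},
\cite[\S1.1]{SaitoLen} and, for (G3), \cite[\S2.7]{SaitoBL} or
\cite[\S10.6]{Hertling}.
\begin{itemize}
\item[(G1)] Let $C_\alpha\subseteq\GG_f$ be the generalized
$\alpha$-eigenspace of $z^{-1}t$. Then $zC_\alpha=C_{\alpha+1}$. The space
$C_\alpha$, with the operator $\exp(-2\pi i\,z^{-1}t)$, is isomorphic to
the generalized $e^{-2\pi i\alpha}$-eigenspace of the monodromy. Each
$\xi\in\GG_f$ has a unique expansion $\sum\xi_\alpha$, with
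$\xi_\alpha\in C_\alpha$ and $\alpha$ bounded below. Put
$V^\beta=\prod_{\alpha\geq\beta}C_\alpha$. If
$\int_{\gamma(t)}\eta=O(t^\beta)$ as $t\to0^+$ for every flat family of
$(N-1)$-cycles $\gamma(t)$ in the Milnor fibres, then
$[d\eta]\in V^\beta$.
\item[(G2)] We have $H\subseteq V^{>0}$, and $C_\alpha\subseteq H$ for
$\alpha>N-1$.
\item[(G3)] Put $\Omega_f=H/zH=\Omega^N/J\Omega^N$, and let
$V^\beta\Omega_f$ be the image of $H\cap V^\beta$. The Grothendieck
residue pairing on $\Omega_f$ is perfect, and it vanishes on
$V^\beta\Omega_f\times V^{\beta'}\Omega_f$ when $\beta+\beta'>N$.
\item[(G4)] Let $S_\alpha(f)$ be the smallest $z^{-1}t$-stable subspace of
$C_\alpha$ containing the components $[\omega]_\alpha$ of all
$\omega\in\Omega^N$. Then
\[
 \widetilde H/t\widetilde H
   =\bigoplus_\alpha S_\alpha(f)/zS_{\alpha-1}(f).
\]
\end{itemize}
By (G2) and (G4),
\begin{equation}\label{eq:criterion}
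 \alpha^+(f)<1+\delta
 \quad\Longleftrightarrow\quad
 S_\alpha(f)=C_\alpha\ \text{ for all }\alpha\geq\delta.
\end{equation}

\subsection{Decay of periods}

The next proof refines Malgrange's argument \cite{Mal74} that periods
tend to zero. We first move the vanishing cycles close to the origin.

\begin{proposition}\label{prop:decay}
If $\omega\in W_c\Omega^N$, then $[\omega]\in V^c$.
\end{proposition}
\begin{proof}
By (G2) we may assume that $c>0$. Choose $d>0$ such that all
$d_i=d/w_i$ are integers. Put $\rho=\sum_i|y_i|^{2d_i}$, so that
$\rho\asymp\|y\|^{2d}$. The critical points of $\rho$ on the fibres of
$f$ form the set
\[
 \Gamma=\{x\neq0:\partial\rho\wedge df=0\}.
\]

\emph{Step 1. On $\Gamma$ we have $\|y\|^{1+w}=O(|f|)$ near the origin.}
Otherwise the curve selection lemma gives a real analytic arc $x(u)$,
with $x(0)=0$ and $x(u)\in\Gamma$ for $u>0$, along which
$f=o(\|y\|^{1+w})$. Write $\partial\rho=\lambda\,df$ along the arc. Since
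$|\partial\rho|=O(\|y\|^{2d-w})$ and $\|y\|=O(|\nabla f|)$, we have
\[
 |\lambda|=O(\|y\|^{2d-1-w}).
\]
Evaluating on the tangent vector of the arc gives
\[
 \lambda\,\frac{df}{du}
   =\sum_i d_i\,|y_i|^{2d_i}\,\frac1{y_i}\frac{dy_i}{du},
\]
where we omit the $y_i$ that vanish identically on the arc. As $u\to0$,
each $(u/y_i)\,dy_i/du$ tends to a positive integer. The right side
therefore has absolute value comparable to $\rho/u$. It follows that
$u\,|df/du|$ is at least a positive multiple of $\|y\|^{1+w}$. Since
$|f|\asymp u\,|df/du|$, this is a contradiction.

\emph{Step 2. Small cycles.}
Inside a fixed small ball, put $B(r)=\{\rho\leq r^{2d}\}$. For small $r$
these are compact contractible neighbourhoods of the origin, by the local
conic structure. Fix $r_0$ so that $B(r_0)$ lies in a Milnor ball. It
also contains a smaller Milnor ball. For small $t>0$, the homology of
$f^{-1}(t)\cap B(r_0)$ therefore maps onto that of the Milnor fibre.

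Put $r(t)=R\,t^{1/(1+w)}$, with $R$ large. By Step~1, the restriction of
$\rho$ to $f^{-1}(t)$ has no critical value in $[r(t)^{2d},r_0^{2d}]$.
Its gradient flow retracts $f^{-1}(t)\cap B(r_0)$ onto
$f^{-1}(t)\cap B(r(t))$. Thus the latter set carries every vanishing
cycle, and each such cycle bounds in $B(r(t))$.

\emph{Step 3. Integration.}
The pairs $\bigl(B(r(t)),f^{-1}(t)\cap B(r(t))\bigr)$ form a bounded
subanalytic family. This family is subanalytically trivial over an
interval $(0,t_0)$, and one fibre can be triangulated \cite{DM}. Hence
every flat family of homology classes is represented by
$\gamma(t)=\partial\Delta(t)$, where $\Delta(t)$ is a subanalytic family
of $N$-chains in $B(r(t))$. The volumes in a bounded subanalytic family
are bounded \cite{Hardt}.

On $B(r(t))$ we have $|\omega|=O(r(t)^{(1+w)c})=O(t^c)$. If
$\omega=d\eta$, then Stokes' formula gives
\[
 \int_{\gamma(t)}\eta=\int_{\Delta(t)}\omega=O(t^c).
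\]
Now apply (G1).
\end{proof}

\subsection{The opposite inclusion}

Duality reduces the opposite inclusion to a statement about colon ideals.
For the $\mm$-adic filtration, estimates of this kind occur in the study
of iterated socles \cite{CHPU}.

\begin{lemma}\label{lem:colon}
If $J\subseteq W_d$ and $a>0$, then
$(J:W_a)\subseteq J+W_{Nd-a-Nw}$.
\end{lemma}
\begin{proof}
Grade $P=\C[Y_1,\ldots,Y_N]$ by $\deg Y_i=\deg y_i$. The map $P\to\OO$
given by $Y_i\mapsto y_i$ is flat, because $y$ is a system of parameters
of a regular local ring. Moreover, $W_c=P_{\geq c}\OO$.

The Artinian ring $P/P_{\geq a}$ has its socle in degrees below $a$.
The last module in its minimal graded free resolution is therefore
generated in degrees below $a+Nw$. Dualizing this resolution gives an
acyclic graded complex
\[
 0\longrightarrow Q_N=P\longrightarrow Q_{N-1}
  \longrightarrow\cdots\longrightarrow Q_0.
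\]
The entries of its first map generate $P_{\geq a}$, and $Q_0$ is
generated in degrees above $-a-Nw$.

Put $F_i=Q_i\otimes_P\OO$ and $F_i^c=(Q_i)_{\geq c}\otimes_P\OO$, and
denote the differential by $\partial$. By flatness, $F_\bullet$ is a free
resolution of a module $M$, and
\begin{equation}\label{eq:strict}
 \partial F_{i+1}\cap F_i^c=\partial F_{i+1}^c.
\end{equation}
Let $(K_\bullet,d_K)$ be the Koszul complex on the partial derivatives of
$f$. The double complex $K\otimes F$ computes
$\operatorname{Tor}_N(\OO/J,M)$ in two ways:
\[
 H_N(K\otimes M)\simeq H_N(F/JF)=(J:W_a)/J.
\]
Explicitly, lift a cycle of $K_N\otimes M$ to $\zeta_0\in K_N\otimes F_0$,
and solve $\partial\zeta_{i+1}=d_K\zeta_i$ with
$\zeta_i\in K_{N-i}\otimes F_i$. Up to sign, the isomorphism sends the
cycle to the class of $\zeta_N\in\OO$.

We have $F_0=F_0^{-a-Nw}$, and $d_K$ raises the filtration index by $d$.
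By \eqref{eq:strict}, we can choose
$\zeta_i\in K_{N-i}\otimes F_i^{\,id-a-Nw}$ for every $i$. In particular,
$\zeta_N\in W_{Nd-a-Nw}$.
\end{proof}

\begin{proposition}\label{prop:compare}
Every class in $V^\beta\Omega_f$ has a representative in
$W_{\beta-4Nw}\Omega^N$.
\end{proposition}
\begin{proof}
If $\beta>N$, then $V^\beta\Omega_f=0$ by (G2) and (G3). Otherwise put
$a=N-\beta+w>0$, and let $h\,dx$ represent the class. By
Proposition~\ref{prop:decay} and (G3), the class is orthogonal to
$W_a\Omega^N$. Since $W_a$ is an ideal and the residue pairing is
perfect, $hW_a\subseteq J$. Lemma~\ref{lem:colon} with $d=1-2w$ gives
$h\in J+W_{\beta-(3N+1)w}$.
\end{proof}

Put $\kappa=4N(N+1)$. Iterating Proposition~\ref{prop:compare} gives
generators for the spaces $C_\alpha$.

\begin{proposition}\label{prop:span}
For $0<\alpha<2$, the space $C_\alpha$ is spanned by the classes
\begin{equation}\label{eq:generator}
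 z^{-l}[q\omega]_{\alpha+l},\qquad -1\leq l\leq N-1,
\end{equation}
where $\omega\in\Omega^N$ and $q$ is a monomial in $y$ with
$\deg q\geq\alpha+l-\kappa w$.
\end{proposition}
\begin{proof}
Let $\xi\in C_\alpha$, and put $\beta_l=\alpha+l-4N(N-1-l)w$. By (G2),
the element $\xi^{(N-1)}=z^{N-1}\xi$ lies in $H\cap V^{\beta_{N-1}}$.

Suppose that $\xi^{(l)}\in H\cap V^{\beta_l}$ is given.
Proposition~\ref{prop:compare} provides
$\omega_l\in W_{\beta_l-4Nw}\Omega^N$ and $\xi^{(l-1)}\in H$ such that
\[
 \xi^{(l)}=[\omega_l]+z\,\xi^{(l-1)}.
\]
Proposition~\ref{prop:decay} shows that $\xi^{(l-1)}\in V^{\beta_{l-1}}$.
Applying this for $l=N-1,\ldots,-1$ gives
\[
 \xi=\sum_{l=-1}^{N-1}z^{-l}[\omega_l]+z^2\xi^{(-2)}.
\]
The last term lies in $V^{>2}$, so it has no component in $C_\alpha$.
Since $\beta_l-4Nw\geq\alpha+l-\kappa w$, taking $\alpha$-components
proves the claim.
\end{proof}

\section{Attainment by explicit perturbations}\label{sec:perturbation}

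A property holds for \emph{generic} $g\in I_{1+2w}$ if it holds whenever
a sufficiently high jet of $g$ lies in a suitable nonempty Zariski open
set.

\subsection{Transport of the Gauss--Manin system}

We compare $f+g$ with $f$ through multiplication by $e^{-g/z}$. This
device is familiar for weighted homogeneous $f$; see, for example,
\cite{LLS}. Proposition~\ref{prop:decay} supplies the convergence needed
here.

For $g\in I_{1+2w}$ and $\omega\in\Omega^N$, put
\[
 \Psi^g(\omega)=\sum_{l\geq0}\frac{(-1)^l}{l!}\,z^{-l}[g^l\omega]\in\GG_f.
\]
By \eqref{eq:W}, the $l$-th term lies in $V^{lw/(1+w)}$. The series
therefore converges in $V^0$, and its $\alpha$-component is a finite sum:
\begin{equation}\label{eq:component}
 \Psi^g_\alpha(\omega)
  =\sum_{l\geq0}\frac{(-1)^l}{l!}\,z^{-l}[g^l\omega]_{\alpha+l}.
\end{equation}

\begin{lemma}\label{lem:transport}
The map $\Psi^g$ induces a $\C(\!(z)\!)$-linear isomorphism
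$\GG_{f+g}\to\GG_f$ commuting with $t$. Under this isomorphism,
$S_\alpha(f+g)$ contains the image of $\Psi^g_\alpha$. That image contains
$z$ times the image of $\Psi^g_{\alpha-1}$.
\end{lemma}
\begin{proof}
For $\eta\in\Omega^{N-1}$ we have
\[
 [g^l\,df\wedge\eta]=z[g^l\,d\eta]+lz[g^{l-1}dg\wedge\eta].
\]
Multiplying by $(-1)^lz^{-l}/l!$ and summing gives
\begin{equation}\label{eq:zlinear}
 \Psi^g\bigl(d(f+g)\wedge\eta\bigr)=z\,\Psi^g(d\eta).
\end{equation}
For exact $\eta$, this shows that $\Psi^g$ is defined on the Brieskorn
lattice of $f+g$. For arbitrary $\eta$, it shows that $\Psi^g$ commutes
with $z$. The relation $tz^{-l}=z^{-l}t-lz^{1-l}$ gives
$t\,\Psi^g(\omega)=\Psi^g((f+g)\omega)$. Thus $\Psi^g$ extends by
continuity to a linear map $\GG_{f+g}\to\GG_f$ commuting with $t$.

The image of $\sum_{i\leq n}z^{-i}[g^i\omega]/i!\in\GG_{f+g}$ tends to
$[\omega]\in\GG_f$ as $n\to\infty$. A $\C(\!(z)\!)$-subspace of $\GG_f$
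is closed, so the map is surjective. By Lemma~\ref{lem:mu} it is
bijective. It preserves the decompositions in (G1), and the remaining
assertions follow from (G4) and \eqref{eq:zlinear}.
\end{proof}

\subsection{A sparse set of monomials}

Divisibility of monomials below refers to their exponents in
$y_1,\ldots,y_N$.

\begin{lemma}\label{lem:cover}
Let $\theta\geq w$ and $e\geq2N\theta$. There is a set of at most
$2(2e/\theta)^{N-1}$ monomials, each of degree greater than $e-2N\theta$,
such that every monomial of degree at least $e$ is divisible by one of
them.
\end{lemma}
\begin{proof}
For each $i$, choose a power $y_i'$ of $y_i$ with degree in
$[\theta,2\theta)$. Take the monomials in $y'$ whose degree lies in
\[
 (e-2N\theta,\ e-2N\theta+2\theta].
\]
Each of their first $N-1$ exponents has at most $e/\theta+1\leq2e/\theta$
possible values. Once these are fixed, the last exponent has at most two.

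Given a monomial of degree at least $e$, round its exponents down to
obtain a monomial in $y'$. This lowers the degree by less than
$2N\theta$. Removing factors $y_i'$ one at a time then reaches the
displayed interval.
\end{proof}

\begin{notation}\label{not:constants}
Define constants depending only on $N$ by
\[
 L=\kappa+N,\qquad s=2(24N)^{N-1},\qquad B=2N^{s+1}.
\]
Put $\delta_w=(4sBL\,w)^{1/N}$, and assume from now on that
$\delta_w\leq1$.
\end{notation}

This choice gives
\begin{equation}\label{eq:budget}
 s\,\delta_w^{1-N}\cdot BLw=\delta_w/4.
\end{equation}
In particular, $BLw\leq\delta_w/4$ and $w\leq\delta_w/(8N)$.

For an integer $b\geq1$, say that a monomial has \emph{rank $b$} if its
degree lies in $[1+bLw,\ 1+bLw+w)$. Every monomial of degree at least
$1+bLw$ has a divisor of rank $b$, since each variable has degree at most
$w$.

Apply Lemma~\ref{lem:cover} with $e=3/2$ and $\theta=1/(8N)$. It gives at
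most $s$ monomials, all of degree greater than $5/4$. Replace the $i$-th
of them by a divisor $v_i$ of rank $N^i$. This is possible because
$N^sLw\leq1/4$.

Apply the lemma again with $e=1+\delta_w/2$ and $\theta=\delta_w/(8N)$.
It gives at most $s\,\delta_w^{1-N}$ monomials, all of degree greater than
$1+\delta_w/4$. Replace the $j$-th of them by a divisor $u_j$ of rank
$jB$. This is possible by \eqref{eq:budget}.

Every monomial of degree at least $3/2$ is now divisible by some $v_i$.
Every monomial of degree at least $1+\delta_w/2$ is divisible by some
$u_j$.

\begin{lemma}\label{lem:factor}
Let $\alpha\geq\delta_w$ and $1\leq l\leq N-1$. Every monomial $q$ of
degree at least $\alpha+l-\kappa w$ has a factorization into monomials
\begin{equation}\label{eq:factor}
 q=p\,u_j\,v_{i_1}\cdots v_{i_{l-1}}.
\end{equation}
If $b=jB+N^{i_1}+\cdots+N^{i_{l-1}}$, then $\deg p>\alpha-(b+1)Lw$.
\end{lemma}
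\begin{proof}
After we remove $r\leq l-1$ factors $v_i$ from $q$, the remaining degree
is at least
\[
 \delta_w+l-r-\kappa w-r(N^sL+1)w
 \geq l-r+\delta_w-BLw\geq l-r+3\delta_w/4.
\]
For $r\leq l-2$ this exceeds $3/2$, so another $v_i$ can be removed. For
$r=l-1$ it exceeds $1+\delta_w/2$, so some $u_j$ can be removed.

The $l$ removed factors have total degree less than $l+bLw+lw$. Hence
$\deg p>\alpha-bLw-(\kappa+l)w$, and $\kappa+l\leq L$.
\end{proof}

\subsection{The saturated lattice}

\begin{proposition}\label{prop:roots}
For generic $g\in I_{1+2w}$, we have $\alpha^+(f+g)<1+\delta_w$.
\end{proposition}
\begin{proof}
By \eqref{eq:criterion} and Lemma~\ref{lem:transport}, it suffices to
show that $\Psi^g_\alpha\colon\Omega^N\to C_\alpha$ is surjective for
$\delta_w\leq\alpha<2$. Only finitely many of these spaces are nonzero.
By \eqref{eq:component} and Proposition~\ref{prop:decay}, the map
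$\Psi^g_\alpha$ depends polynomially on the class of $g$ modulo $W_3$.
Surjectivity is thus a Zariski open condition. It is enough to fix
$\alpha$ and find one $g$ for which it holds.

For $\sigma,\lambda\in\C$, consider
\begin{equation}\label{eq:g}
 g=\sigma\sum_i\lambda^{N^i}v_i+\sigma^{N+1}\sum_j\lambda^{jB}u_j.
\end{equation}
By \eqref{eq:W}, this lies in $I_{1+2w}$. Expand the powers of $g$ in
\eqref{eq:component} into products of the $u_j$ and $v_i$. The exponent
of $\lambda$ attached to a product is its total rank. We will recover
each generator \eqref{eq:generator} from the image of $\Psi^g_\alpha$.

\emph{Step 1. Products of large rank do not contribute.}
Let $p$ be a monomial with $\deg p>\beta-(b+1)Lw$, where $b\geq0$. Let
$\Pi$ be a product of $n$ factors with total rank at least $b+1$. Then
$\deg(p\Pi)>\beta+n$, and Proposition~\ref{prop:decay} gives
$[p\Pi\omega]_{\beta+n}=0$. Thus $\Psi^g_\beta(p\omega)$ has degree at
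most $b$ in $\lambda$.

\emph{Step 2. Generators with $l=-1$ or $l=0$.}
Apply Step~1 with $p=q$, $\beta=\alpha+l$ and $b=0$. Only the empty
product remains, so
\[
 \Psi^g_{\alpha+l}(q\omega)=[q\omega]_{\alpha+l}.
\]
By Lemma~\ref{lem:transport}, these generators lie in the image of
$\Psi^g_\alpha$ for all $\sigma$ and $\lambda$.

\emph{Step 3. Generators with $l\geq1$.}
Factor $q$ as in \eqref{eq:factor}. By Step~1, $\Psi^g_\alpha(p\omega)$
has degree at most $b$ in $\lambda$. The coefficient of $\lambda^b$ comes
from the products of total rank $b$. One of these is
$u_jv_{i_1}\cdots v_{i_{l-1}}$, which carries the factor $\sigma^{N+l}$.
Note that $N+l<2N$.

We claim that every other product of rank $b$ carries a multiple of
$\sigma^{2N}$. There are three cases.
\begin{itemize}
\item A product with no factor $u$ has at least $2N$ factors $v$, because
$b\geq B=2N\cdot N^s$.
\item A product with two or more factors $u$ carries a multiple of
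$\sigma^{2N+2}$.
\item A product with one factor $u_{j'}$ and $r$ factors $v$ carries
$\sigma^{N+1+r}$. If this exponent is below $2N$, then $r\leq N-2$, and
the factors $v$ have total rank below $B$. Division of $b$ by $B$ gives
$j'=j$. The base-$N$ digits of the remainder then determine the factors
$v$.
\end{itemize}
This proves the claim. Consequently, for a nonzero rational number $c$,
\begin{equation}\label{eq:limit}
 \lim_{\sigma\to0}\ \lim_{\lambda\to\infty}\
 \sigma^{-N-l}\lambda^{-b}\,\Psi^g_\alpha(p\omega)
 =c\,z^{-l}[q\omega]_{\alpha+l}.
\end{equation}

\emph{Step 4. Conclusion.}
By Proposition~\ref{prop:span}, we can choose a basis of $C_\alpha$ among
the classes \eqref{eq:generator}. Steps~2 and~3 attach to each basis
vector an element of the image of $\Psi^g_\alpha$. The determinant of
these elements has a nonzero iterated limit, as in \eqref{eq:limit}. It
is therefore nonzero for some $\sigma$ and $\lambda$, and then
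$\Psi^g_\alpha$ is surjective.
\end{proof}

\subsection{The Tjurina number}\label{sec:tjurina}

We need a form of Teissier's idealistic Bertini theorem \cite{Teissier}.

\begin{lemma}\label{lem:bertini}
Let $g$ be a generic linear combination of finitely many generators of an
$\mm$-primary ideal $\fb\subseteq\mm^2$. Then
$\fb\subseteq\overline{J(g)}$. In particular, $g$ has an isolated
critical point.
\end{lemma}
\begin{proof}
Take a log resolution of $\fb$ that is an isomorphism outside the origin.
By Bertini's theorem, the strict transform of $g=0$ is transverse to all
strata of the exceptional divisor. At any point of that divisor, choose
coordinates $\xi$ in which $\fb$ is generated by a nonconstant monomial
$\xi^a$, and $g$ equals either $\xi^a$ or $\xi^a\xi_N$ with $a_N=0$.
In both cases $\xi^a$ lies in the ideal of the derivatives
$\partial g/\partial\xi_i$. By the chain rule, it lies in the pullback of
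$J(g)$.
\end{proof}

\begin{proposition}\label{prop:tjurina}
For generic $g\in I_{1+2w}$, we have
\[
 \tau(f+g)\leq\bigl(c_N+O(w^{1/2})\bigr)\mu(f),
\]
where the implied constant depends only on $N$.
\end{proposition}
\begin{proof}
Put $k=\lfloor w^{-1/2}\rfloor\geq2$. For each $i$, choose a power $y_i'$
of $y_i$ with weight in $[1/k,\,1/k+w)$. Let $\mathfrak q$ be the ideal
generated by the $y_i'$, and let $e$ be its colength. Since
$w\leq1/k^2$,
\[
 |\nabla f|=O\bigl(\|y\|^{(k^2-1)/k^2}\bigr)
           =O\bigl(\max_i|y_i'|^{k-1}\bigr).
\]
Thus $J\subseteq\overline{\mathfrak q^{k-1}}$, and
\begin{equation}\label{eq:mulower}
 \mu(f)\geq e(k-1)^N.
\end{equation}
Also $\mathfrak q^{k+1}\subseteq I_{1+1/k}\subseteq I_{1+2w}$.

Let $\varphi$ be a generic polynomial in $N$ variables with terms of
ordinary degrees $k+1$ and $k+2$. Write
$\sum h_iT^i=(1+T+\cdots+T^{k-1})^N$. By
\cite[Theorems~1 and~3]{HYYZ},
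\[
 \mu(\varphi)=k^N,\qquad
 \tau(\varphi)=\sum_i\max\{h_i-h_{i-k-2},0\}.
\]
Since $(h_i)$ is symmetric and unimodal, the last sum telescopes to a sum
of $k+2$ consecutive $h_i$.

Let $U_1,\ldots,U_N$ be independent and uniform on $[0,1]$. Then
$h_i/k^N$ is the probability that $\sum_j\lfloor kU_j\rfloor=i$. Hence
$\tau(\varphi)/k^N$ is at most the probability that $\sum_jU_j$ lies in
some fixed interval of length $1+(N+1)/k$. The density of this sum is
symmetric, unimodal and at most one. Therefore
\[
 \tau(\varphi)\leq\bigl(c_N+(N+1)/k\bigr)k^N.
\]

Put $g_0=\varphi(y')\in\mathfrak q^{k+1}$. Let $J_0\supseteq J(g_0)$ be
generated by the partial derivatives of $\varphi$, evaluated at $y'$. The
ring $\OO$ is free of rank $e$ over $\C\{y'\}$. Hence $J_0$ has colength
$ek^N$, and $(g_0,J_0)$ has colength $e\tau(\varphi)$.
Lemma~\ref{lem:bertini} gives $\mu(g_0)\leq e(k+1)^N$. It follows that
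\begin{align*}
 \tau(g_0)&\leq\dim_\C\OO/(g_0,J_0)+\dim_\C J_0/J(g_0)\\
 &\leq e\bigl(\tau(\varphi)+(k+1)^N-k^N\bigr)
 \leq\bigl(c_N+O(1/k)\bigr)\mu(f),
\end{align*}
where the last step uses \eqref{eq:mulower}.

For small $\sigma\neq0$, upper semicontinuity gives
\[
 \tau(f+g_0/\sigma)=\tau(\sigma f+g_0)\leq\tau(g_0).
\]
The bound thus holds for one element of $I_{1+2w}$. By semicontinuity, it
holds for a generic one.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{Constructing scales}

\begin{lemma}\label{lem:weighted}
Every germ $f$ in the family of Theorem~\ref{thm:families}(1) has a scale
of mesh $w=1/(m-1)$ for which $f+I_{1+2w}$ lies in the family.
\end{lemma}
\begin{proof}
Take $y=x$, with rational weights normalized so that $f_0$ has weight
one. The $x_i$-axis is not contained in the critical locus of $f_0$.
Hence $f_0$ contains a monomial $x_i^ax_j$, possibly with $j=i$. Here
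$a\geq m-1$, so $w_i\leq w$. It follows that $J(f)\subseteq I_{1-w}$.

By homogeneity, the function
$\max_i|\partial_if_0|/\|x\|^{1-w_i}$ has a positive lower bound. Terms
of higher weight change it by $o(1)$ at the origin. Thus
$\|x\|=O(|\nabla f|)$. Finally, every element of $I_{1+2w}$ consists of
terms of weight greater than one.
\end{proof}

\begin{lemma}\label{lem:ideal}
Let $\fa$ be $\mm$-primary and let $k\geq N+2$. Suppose that
$J(f)\subseteq\fa^{k-2}$ and $\fa^k\subseteq\overline{J(f)}$. Then $f$ has
a scale of mesh $w=(N+1)/k$ with $I_{1+2w}\subseteq\fa^k$.
\end{lemma}
\begin{proof}
Let $y$ generate a minimal reduction of $\fa$, and give each $y_i$ the
weight $1/k$. The inclusion $\fa^k\subseteq\overline{J(f)}$ gives
$\|y\|=O(|\nabla f|)$. The Brian\c con--Skoda theorem
\cite[\S9.6]{Laz} gives
\[
 J(f)\subseteq\overline{(y)^{k-2}}\subseteq(y)^{k-N-1}=I_{1-w}.
\]
Moreover, $I_{1+2w}\subseteq I_1=(y)^k\subseteq\fa^k$.
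\end{proof}

When $\eps(\fb)$ is small, a multiplier ideal provides an approximate
root of $\fb$. This use of subadditivity follows Ein, Lazarsfeld and
Smith \cite{ELS}.

\begin{lemma}\label{lem:root}
Let $\fb$ be $\mm$-primary, and suppose that $\eps(\fb)\leq1/k^2$ for an
integer $k\geq2$. Then there is an $\mm$-primary ideal $\fa$ such that
$\fb\subseteq\fa^{k-1}$ and $\fa^k\subseteq\overline\fb$.
\end{lemma}
\begin{proof}
Let $\fa$ be the multiplier ideal $\mathcal J(\fb^{1/(k-1)})$.
Subadditivity \cite[Theorem~9.5.20]{Laz} gives
$\fb\subseteq\mathcal J(\fb)\subseteq\fa^{k-1}$. For each divisor $E$ in
the definition of $\eps(\fb)$,
\[
 \ord_E\fa\geq\frac{\ord_E\fb}{k-1}-A_E
 \geq\Bigl(\frac1{k-1}-\frac1{k^2}\Bigr)\ord_E\fb
 \geq\frac{\ord_E\fb}{k}.
\]
These divisors determine $\overline\fb$, so
$\fa^k\subseteq\overline\fb$. The two inclusions show that $\fa$ is
$\mm$-primary.
\end{proof}

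\subsection{Completion of the estimates}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:families}]
The lower bound for $\tau/\mu$ is \eqref{eq:MZ}. The upper bounds in
\eqref{eq:main} are trivial when $\delta\geq N$. By enlarging $C$, we may
therefore assume that $1/m$, $\eps(f)$ or $\eps(\fb)$ is smaller than any
chosen positive constant depending on $N$.

In each case we find a scale for $f$ such that $f+I_{1+2w}$ lies in the
family under consideration.
\begin{itemize}
\item For Theorem~\ref{thm:main}, put $k=\lfloor\eps(f)^{-1/2}\rfloor$.
Apply Lemma~\ref{lem:root} to $J(f)$, and then apply
Lemma~\ref{lem:ideal}. The mesh is $(N+1)/k$. By Lemma~\ref{lem:mu}, the
jets of $f+I_{1+2w}$ lie in $\Sigma_\mu$.
\item For Theorem~\ref{thm:families}(1), use Lemma~\ref{lem:weighted}.
\item In (2), the family is irreducible, so we may choose $f$ to satisfy
Lemma~\ref{lem:bertini}. Then $\fa^m\subseteq\overline{J(f)}$ and
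$J(f)\subseteq\fa^{m-1}$. Use Lemma~\ref{lem:ideal} with $k=m$.
\item In (3), we may again choose $f$ to satisfy
Lemma~\ref{lem:bertini}. Put $k=\lfloor\eps(\fb)^{-1/2}\rfloor$, and take
$\fa$ from Lemma~\ref{lem:root}. Then $f\in\fa^{k-1}$, so
$J(f)\subseteq\fa^{k-2}$. Also
$\fa^k\subseteq\fb\subseteq\overline{J(f)}$. Use Lemma~\ref{lem:ideal}.
\end{itemize}

By our reduction, $\delta_w\leq1$. For $C$ large in terms of $N$, the
number $\delta$ is at least $\delta_w$ and at least the error term in
Proposition~\ref{prop:tjurina}. Lemma~\ref{lem:mu} and
Propositions~\ref{prop:roots} and~\ref{prop:tjurina} show that $f+g$
satisfies \eqref{eq:main} for generic $g\in I_{1+2w}$.

Such a $g$ can be chosen with arbitrarily small jet. Since $f$ is
general, $f+g$ then has the same Tjurina number and Bernstein--Sato
polynomial as $f$. This proves \eqref{eq:main} for $f$. The sharpness
statement is Proposition~\ref{prop:sharp} below.
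\end{proof}

\subsection{Multiplicities and distribution of the roots}

\begin{proof}[Proof of Theorem~\ref{thm:roots}]
\emph{(1).}
For $\delta\leq\alpha\leq1$, we have $S_\alpha(f)=C_\alpha$ by
\eqref{eq:criterion}, and $S_{\alpha-1}(f)=0$ by (G2). By (G4), the
generalized $\alpha$-eigenspace of $\widetilde H/t\widetilde H$ is
$C_\alpha$. Both assertions follow from (G1) and Malgrange's theorem.

\emph{(2).}
Since $\delta<1$, the preceding proof supplies a scale of mesh
$w\leq\min\{\delta,1/2\}$. Put $n=\ord f-1$. The inclusion
$J\subseteq I_{1-w}$ gives $n\geq(1-w)/w$, and $\mu\geq n^N\geq n^2$.

In an embedded resolution, every exceptional divisor over the origin has
multiplicity greater than $n$. By A'Campo's formula \cite{ACampo}, the
$j$-th power of the monodromy on the middle cohomology therefore has
trace $(-1)^N$ for $1\leq j\leq n$. The Erd\H os--Tur\'an inequality
bounds the discrepancy of the eigenvalues on the unit circle by
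\[
 O\Bigl(\frac1n+\sum_{j=1}^n\frac1{j\mu}\Bigr)=O(w).
\]
By (G1) and (G4), these eigenvalues are the numbers $e^{-2\pi i\alpha}$,
where $\alpha$ runs over the $b$-exponents. The exponents greater than
one lie in $(1,1+\delta)$, so there are $O(\delta\mu)$ of them. This
proves (2).

\emph{(3).}
All roots of $b_f$ lie in $(-2,0)$. Put $s=-j$ in the functional equation
$P(s)f^{s+1}=b_f(s)f^s$. For every $j\geq2$, this gives
$f^{-j}\in\mathcal D\cdot f^{-j+1}$.
\end{proof}

\section{Boundary cases and examples}\label{sec:examples}

\subsection{Ordinary multiple points}

Ordinary points occur in both (1) and (2) of
Theorem~\ref{thm:families}. They show that the order of the bound is
optimal.

\begin{proposition}\label{prop:sharp}
Let $f$ have multiplicity $m$ and smooth projective tangent cone. Then,
as $m\to\infty$,
\[
 \alpha^+(f)\geq1+\bigl((N!)^{1/N}-o(1)\bigr)m^{-1/N}.
\]
\end{proposition}
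\begin{proof}
The monodromy is that of the Fermat polynomial. It is semisimple, and
\[
 \dim_\C C_{j/m}=\frac{(m-1)^N-(-1)^N}{m}\qquad(0<j<m).
\]
The coordinates, with all weights equal to $1/(m-1)$, form a scale of
mesh $1/(m-1)$. Proposition~\ref{prop:decay} gives
$[\mm^i\Omega^N]\subseteq V^{i/m}$. Thus $[\omega]_{j/m}$ depends only on
the $j$-jet of $\omega$. Semisimplicity then gives
\[
 \dim_\C S_{j/m}(f)\leq\binom{j+N}{N}.
\]
If this is less than $\dim_\C C_{j/m}$, then $\alpha^+(f)\geq1+j/m$ by
\eqref{eq:criterion}. The largest such $j$ is asymptotic to
$(N!\,m^{N-1})^{1/N}$.
\end{proof}

\subsection{Brieskorn--Pham polynomials and Newton polyhedra}

Let $f_0=\sum_ix_i^{a_i}$, with $m=\min_ia_i$. This polynomial has
\[
 \alpha^+(f_0)=N-\sum_i1/a_i,\qquad \tau(f_0)=\mu(f_0).
\]
After general terms of higher weight are added,
Theorem~\ref{thm:families}(1) gives $\alpha^+\leq1+o(1)$ and
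$\tau/\mu\to c_N$ as $m\to\infty$. No condition is imposed on the ratios
of the $a_i$ or on their common divisors.

Now consider a convenient Newton polyhedron whose compact facets lie on
hyperplanes $\sum_i\ell_{F,i}\,\nu_i=1$. Its lattice points define an
integrally closed monomial ideal $\fb$, and
\[
 \eps(\fb)=\max_F\sum_i\ell_{F,i}.
\]
Theorem~\ref{thm:families}(3) applies with a constant that does not
depend on the number of facets. Under dilation of the polyhedron by $m$,
part (2) gives the sharper rate $m^{-1/N}$ for general elements of
$\fb^m$.

\subsection{Large values of $\eps$}

The error term in Theorem~\ref{thm:main} cannot be replaced by one that
tends to zero with $1/\mu$. The germ $x_1^{k+1}+x_2^2+\cdots+x_N^2$ is
simple, hence general. It has
\[
 \tau=\mu=k,\qquad \alpha^+=\frac{N-1}{2}+\frac{k}{k+1},\qquad
 \eps=N-1+\frac1k.
\]

\end{document}
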